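# Character counts of GLₙ(ℤ/pˡ) are not PORC: counterexamples to conjectures of Onn and Vernet

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every ℓ ≥ 2 and every sufficiently large n, there is a polynomial D such that the number of irreducible characters of GLₙ(ℤ/pˡ) of degree D(p) is not polynomial on residue classes (PORC). This disproves the strong form of Onn's conjecture. In fact, the point count of every scheme of finite type over ℤ is a combination of such character counts. We also disprove, in every depth ℓ ≥ 2, the conjecture that Kac's polynomiality theorem for quivers extends to truncated polynomial rings.

## 1. Introduction

Let $\mathfrak o$ be a complete discrete valuation ring with residue field $\mathbb F_q$ of characteristic $p$, and let $\mathfrak o_\ell$ be its quotient of length $\ell$. Write $\operatorname{irr}(G,d)$ for the number of irreducible complex characters of $G$ of degree $d$.

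### Previous results

Onn [O, Conjecture 1.3] made two conjectures about automorphism groups of finite $\mathfrak o$-modules, in particular about $\mathrm{GL}_n(\mathfrak o_\ell)$. The weak form says that the complex group algebra depends on $\mathfrak o$ only through $q$. The strong form says that the multiplicities of the character degrees are polynomials in $q$. The degrees themselves vary with $q$, as in Onn's rank-two formulas. So the strong form predicts that, for each polynomial $D$, the function $\operatorname{irr}(\mathrm{GL}_n(\mathfrak o_\ell),D(q))$ is a polynomial for large $q$.

The best previous results are all positive.

* The strong form holds for $\ell=1$ (Green [G]) and for $n=2$ (Onn [O]). It holds for $n=3$ away from small primes ([AKOV], [OPS]). Singla [S] constructed all representations for $n=4$, $\ell=2$.
* The weak form holds for $\mathrm{GL}_n(\mathfrak o_2)$ [S]. Hadas [Ha] proved that, for fixed $n,\ell$ and large $p$, the groups $\mathrm{GL}_n(\mathbb F_q[t]/(t^\ell))$ and $\mathrm{GL}_n(W_\ell(\mathbb F_q))$ have the same character degrees with multiplicity. Here $W_\ell$ denotes Witt vectors of length $\ell$.
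* Jackson [J] proved that, in large fixed characteristic, the degrees are values of finitely many polynomials.

There is a parallel problem for quivers. Let $A_{Q,\nu,\ell}(q)$ count the isomorphism classes of absolutely indecomposable, locally free representations of a quiver $Q$ over $\mathbb F_q[t]/(t^\ell)$ with rank vector $\nu$. This is a polynomial for $\ell=1$ (Kac [K]), for ranks at most one ([HLR], [W]), and for one-vertex quivers in rank at most three [V]. Vernet [V, §1] conjectured that it always lies in $\mathbb Z_{\ge0}[q]$.

### New results

**Theorem A.** *Let $\ell\ge2$ and let $X$ be a scheme of finite type over $\mathbb Z$. For every sufficiently large $n$ there are $D_1,\dots,D_s\in\mathbb Z[T]$ and $F_1,\dots,F_s\in\mathbb Q(T)$ such that*
$$|X(\mathbb F_q)|=\sum_{i=1}^sF_i(q)\,\operatorname{irr}\big(\mathrm{GL}_n(\mathfrak o_\ell),D_i(q)\big)$$
*for all $q$ of sufficiently large characteristic. Here $\mathfrak o_\ell$ may be $\mathbb F_q[t]/(t^\ell)$ or $W_\ell(\mathbb F_q)$.*

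Call a function on a set of prime powers *finitely uniform* if there are finitely many rational functions such that, at all but finitely many $q$, it agrees with one of them. PORC functions are finitely uniform. Sums and products of finitely uniform functions are finitely uniform.

**Corollary B.** *For every $\ell\ge2$ and every sufficiently large $n$ there is $D\in\mathbb Z[T]$ such that $p\mapsto\operatorname{irr}(\mathrm{GL}_n(\mathbb Z/p^\ell),D(p))$ is not finitely uniform. The same holds for $\mathbb F_p[t]/(t^\ell)$. Hence the strong form of Onn's conjecture is false.*

**Theorem C.** *For every $\ell\ge2$ there are $Q$ and $\nu$ such that $A_{Q,\nu,\ell}$ is not finitely uniform on prime powers, even after finitely many characteristics are discarded. Hence Vernet's conjecture is false.*

By the theorems of Green and Kac, the range $\ell\ge2$ is optimal. We do not determine the least $n$ in Corollary B. Nor do we decide whether the total number of characters is polynomial.

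### Method

Our starting point is the method of Higman [Hi] as refined by Evseev [E]. One sorts tuples of matrices by a *type* that records how the members are related to each other, and evaluates orbit-counting sums one type at a time. Over a field, the number of classes of each type is polynomial. We introduce the analogous invariant over $\mathbb F_q[t]/(t^\ell)$, the *profile*, and run the argument backwards. Section 3 shows that profile counts are universal. Sections 4–7 recover individual profile counts from character counts and from quiver counts.

Working with the span of a family of counting functions follows Belkale and Brosnan [BB]. Encoding equations by incidences goes back to von Staudt and Mnëv.

## 2. Profiles

Put $k=\mathbb F_q$ and $R=k[t]/(t^\ell)$, with $\ell\ge2$. Dimensions are over $k$.

An *object* is an $R[x]$-module that is free of finite positive rank over $R$. Objects are always counted up to isomorphism, so those of rank $n$ are the similarity classes in $M_n(R)$. An object $M$ is *nilpotent* if $x$ acts nilpotently, and *absolutely indecomposable* if $\operatorname{End}(M)/\mathrm{rad}=k$. For monic $f$, put
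$$C(f)=R[x]/(f),\qquad \langle M,M'\rangle=\dim\operatorname{Hom}_{R[x]}(M,M').$$

**Lemma 1.**

1. $\langle M,M'\rangle=\langle M',M\rangle\le\ell\operatorname{rk}M\operatorname{rk}M'$. *This number is positive if both objects are nilpotent.*
2. $\langle M,M\rangle\ge\ell\operatorname{rk}M$, *with equality exactly when $M\cong C(f)$ for some $f$.*
3. $\langle C(f),M\rangle=\dim M/fM$.
4. *If $\operatorname{End}(M)/\mathrm{rad}\cong\prod_uM_{m_u}(\mathbb F_{q^{d_u}})$, then $M\cong\bigoplus_uM_u^{m_u}$. Here the $M_u$ are pairwise non-isomorphic, $\operatorname{End}(M_u)/\mathrm{rad}\cong\mathbb F_{q^{d_u}}$, and $d_u$ divides $\operatorname{rk}M_u$.*

*Proof.* (1) The maps $Z\mapsto ZY-Y'Z$ and $Z'\mapsto YZ'-Z'Y'$ are adjoint under the perfect pairing given by the coefficient of $t^{\ell-1}$ in $\operatorname{tr}(ZZ')$. This gives symmetry, and the bound is clear. Every nilpotent object has $R[x]/(t,x)$ as both a quotient and a submodule, which gives positivity.

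(2) Lift the matrix $Y$ of $x$ to $k[[t]]$. Then $\operatorname{ad}Y$ has at least $\operatorname{rk}M$ zero elementary divisors, each contributing $\ell$ to $\langle M,M\rangle$. Any further non-unit elementary divisor contributes at least $1$. So equality holds exactly when the centralizer of $Y\bmod t$ has dimension $\operatorname{rk}M$, that is, when $M/tM$ is cyclic. Now apply Nakayama's lemma.

(3) The Hom space is the kernel of $f$ on $M$.

(4) This is the Krull–Schmidt theorem. The field $\mathbb F_{q^{d_u}}$ lifts to $\operatorname{End}(M_u)$ and acts on $M_u/tM_u$, which gives the divisibility. ∎

The *profile* of a tuple $(M_1,\dots,M_r)$ is $\tau=(\nu_i,h_{ij})$, where $\nu_i=\operatorname{rk}M_i$ and $h_{ij}=\langle M_i,M_j\rangle$. Let $N_\tau(q)$ be the number of tuples of **nilpotent** objects with profile $\tau$. Call $\tau$ *good* if the following hold.

* **(G1)** We have $\nu_1=1$ and all $h_{ij}>0$. Over every finite field, every nilpotent tuple with profile $\tau$ consists of absolutely indecomposable objects.
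* **(G2)** For every divisor $s>1$ of $\nu_i$, we have $h_{ii}<s(\ell\nu_i-s+1)$.
* **(G3)** If $i\ne j$, $\nu_i=\nu_j$ and $h_{ii}=h_{jj}$, then $h_{ij}\le h_{ii}-2$.

Condition (G2) is automatic when $h_{ii}=\ell\nu_i$, because $(s-1)(\ell\nu_i-s)>0$. Condition (G3) forces the objects to be pairwise non-isomorphic.

## 3. Profile counts are universal

We identify functions of $q$ that agree at all but finitely many prime powers, and we take spans over $\mathbb Q(q)$.

**Proposition 2.** *For each $\ell\ge2$, the span of the $N_\tau$ with $\tau$ good contains $|X(\mathbb F_q)|$ for every scheme $X$ of finite type over $\mathbb Z$.*

The proof occupies this section.

### 3.1. Incidence counts

Let $\Gamma$ be a finite bipartite graph with point-vertices and line-vertices. Let $\operatorname{inc}_\Gamma(q)$ count the assignments of points and non-vertical lines of $k^2$ to these vertices under which edges give incident pairs. We show that these functions span all point counts.

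Two points lie on $z\in\{0,1,q\}$ common non-vertical lines, and $z=1$ exactly when their abscissae differ. Adding $j$ line-vertices adjacent to both weights each assignment by $z^j$. The polynomial $z(q-z)/(q-1)$ is the indicator of $z=1$. So, within the span, we may impose that given pairs of points have equal or unequal abscissae. Dually, we may impose that given pairs of lines have equal or unequal slopes.

A *frame* consists of points $O,U$ with different abscissae, the line $OU$, and a line through $O$ of different slope. The group of maps
$$(\xi,\zeta)\mapsto(\alpha\xi+\alpha',\ \beta\zeta+\beta'\xi+\beta''),\qquad\alpha\beta\ne0,$$
preserves all our conditions and acts simply transitively on frames. After dividing by its order $q^3(q-1)^2$, we may fix $O=(0,0)$, $U=(1,1)$, and the lines $\zeta=\xi$ and $\zeta=0$.

By stratification we may assume that $X$ is affine. Move negative terms across its equations and name all intermediate results. This presents $X$ by equations $z_3=z_1z_2+z_4$, where each $z_i$ is a variable, $0$ or $1$.

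Represent $z$ by the point $(z,z)$ of $OU$. Our conditions determine $(z,z')$ from $(z,z)$ and $(z',z')$: it has the abscissa of the first and lies on the horizontal line through the second. The equation says that $(z_2,z_3)$ lies on the line through $(0,z_4)$ parallel to the line joining $O$ to $(1,z_1)$. All auxiliary points and lines exist and are unique. So $|X(\mathbb F_q)|$ lies in the span of the $\operatorname{inc}_\Gamma$.

### 3.2. The case ℓ ≥ 3

A *$\Gamma$-tuple* consists of:

* three objects $S_1,S_2,S_3$ of rank one, with $\langle S_i,S_j\rangle=1$ for $i\ne j$;
* for each line-vertex, an object $M$ of rank two with $\langle M,M\rangle=2\ell$ and $\langle S_1,M\rangle,\langle S_2,M\rangle\ge\ell-1$;
* for each point-vertex, an object $M$ of rank three with $\langle M,M\rangle=3\ell$, $\langle S_1,M\rangle=\langle S_2,M\rangle=\ell$ and $\langle S_3,M\rangle\ge3$.

We also require $\langle M,M'\rangle=2\ell$ along each edge. Call the tuple *reduced* if $\langle M,M'\rangle\le\langle M,M\rangle-2$ for distinct vertices of the same kind. All these conditions depend only on the profile.

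Translate $x$ by an element of $R$ so that $S_1=C(x)$, $S_2=C(x-s)$ and $S_3=C(x-s')$. Then $s$, $s'$ and $s-s'$ have valuation one. By Lemma 1, every object in the tuple is of the form $C(f)$, and $\langle C(x-y),C(f)\rangle$ is the valuation of $f(y)$, taken to be $\ell$ if $f(y)=0$. Hence the permitted line objects and point objects are exactly the $C(g)$ and $C(f)$ with
$$g=x(x-s)+bx+b',\qquad b\in t^{\ell-2}R,\quad b'\in t^{\ell-1}R,$$
$$f=x(x-s)(x+\eta)+ax,\qquad \eta\in tR,\quad a\in t^{\ell-1}R.$$
The condition $\eta\in tR$ comes from $S_3$, since $f(s')=s'(s'-s)(s'+\eta)$.

All these objects are absolutely indecomposable. Before translation, $x$ has a single common eigenvalue in $k$ on all of them. Let $\Theta_\Gamma(q)$ count the $\Gamma$-tuples with eigenvalue $0$, and let $\Theta^\circ_\Gamma(q)$ count the reduced ones among them. Every other eigenvalue gives the same counts.

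Direct expansion gives
$$f-(x+\eta-b)g=\big(a-b\eta-(b'+bs-b^2)\big)x.$$
Since $\ell\ge3$, we have $b^2\in t^{\ell-1}R$. Define coordinates $\xi,\zeta,\beta,\gamma\in k$ by
$$\eta\equiv\xi t\pmod{t^2},\qquad a=\zeta t^{\ell-1},$$
$$b\equiv\beta t^{\ell-2}\pmod{t^{\ell-1}},\qquad b'+bs-b^2=\gamma t^{\ell-1}.$$
The edge condition means $g\mid f$, which is precisely $\zeta=\beta\xi+\gamma$.

Each point $(\xi,\zeta)$ comes from $q^{\ell-2}$ objects, and each line $(\beta,\gamma)$ comes from $q$ objects. There are $q^{3\ell-5}(q-1)(q-2)$ nilpotent triples $(S_i)$. So $\Theta_\Gamma$ is a nonzero polynomial times $\operatorname{inc}_\Gamma$.

Now take two permitted polynomials $f,f'$ of the same degree $\nu\in\{2,3\}$. The inequality $\langle C(f),C(f')\rangle\ge\ell\nu-1$ says that $f'-f$ lies in the socle $k\,t^{\ell-1}x^{\nu-1}$ of the local ring $R[x]/(f)$. This is an equivalence relation. Each class consists of $q$ permitted objects with the same coordinates. Therefore
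$$\Theta_\Gamma=\sum_\pi q^{|\Gamma|-|\Gamma/\pi|}\,\Theta^\circ_{\Gamma/\pi},$$
where $\pi$ runs over the ways of identifying vertices of the same kind and $|\Gamma|$ is the number of vertices.

Thus the $\Theta^\circ_\Gamma$ span all point counts. Each is a finite sum of functions $N_\tau$, and the profiles that occur satisfy (G1)–(G3). This proves Proposition 2 for $\ell\ge3$.

### 3.3. The case ℓ = 2

We embed length three in length two. Reductions of this kind appear in [S]. We need one whose image can be recognized from profiles.

For $Y(t)\in\mathrm{GL}_m(k[t]/(t^3))$, let $\Phi Y=(k[x]/(x^6))^m$, with $t$ acting as $x^3Y(x)$. This operator has square zero and rank $3m$. So $\Phi Y$ is a nilpotent object of rank $3m$ over $R=k[t]/(t^2)$.

Morphisms $\Phi Y\to\Phi Y'$ are matrices over $k[x]/(x^6)$ whose reductions modulo $x^3$ intertwine $Y$ and $Y'$. Hence $\Phi$ is injective on isomorphism classes, preserves absolute indecomposability, and satisfies
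$$\langle\Phi Y,\Phi Y'\rangle=3mm'+\langle Y,Y'\rangle .$$

Consider nilpotent tuples $(S,F_1,F_2,M_1,\dots,M_r)$ of ranks $(1,6,6,3\nu_1,\dots,3\nu_r)$ with
$$\langle F_j,F_j\rangle=12,\qquad\langle F_1,F_2\rangle=9,\qquad\langle S,M_i\rangle=\nu_i,$$
$$\langle F_j,M_i\rangle=6\nu_i,\qquad\langle M_i,M_j\rangle=3\nu_i\nu_j+h_{ij}.$$
Here $(\nu_i,h_{ij})$ ranges over the profiles of reduced $\Gamma$-tuples in length three.

There are $q$ choices for $S$. Translate so that $S=C(x)$. Then $F_j=C(x^6+t\varphi_j)$ with $\varphi_j\in k[x]$ of degree less than $6$. The equation $\langle F_1,F_2\rangle=9$ says that $\varphi_1-\varphi_2$ vanishes to order exactly $3$ at $0$.

Both polynomials $x^6+t\varphi_j$ annihilate $M_i$, so $tx^3M_i=0$. It follows that $x^3M_i\subseteq tM_i$, and hence $x^6M_i=0$. Since $\dim M_i=6\nu_i$ and $\dim M_i/xM_i=\nu_i$, the module $M_i$ is free over $k[x]/(x^6)$. So $t$ acts as $x^3Y_i(x)$, and $Y_i$ is invertible because $t$ has rank $3\nu_i$. Finally, $t\varphi_jM_i=0$ forces $x^3\mid\varphi_j$.

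Conversely, all such data satisfy the conditions. There are $q^5(q-1)$ pairs $(\varphi_1,\varphi_2)$, and $(Y_i)$ is any reduced $\Gamma$-tuple with nonzero eigenvalue. So the number of tuples is $q^6(q-1)^2\,\Theta^\circ_\Gamma$, with $\Theta^\circ_\Gamma$ computed in length three.

It remains to check that the profiles are good. Condition (G1) is clear. Condition (G3) is inherited by the $M_i$, and it holds for $F_1,F_2$. It is vacuous between $F_j$ and an $M_i$ of rank six, because $12\ne18$. For (G2), the non-cyclic objects have rank and diagonal entry $(6,18)$ or $(9,36)$. The required bounds are $22,30,42$ in the first case and $48,90$ in the second. ∎

## 4. Characters and similarity classes

Write $\operatorname{cod}\chi=|G|/\chi(1)$ for $\chi\in\operatorname{Irr}(G)$. For a $k$-algebra $A$ and a linear form $f\in A^*$, put
$$A_f=\{a\in A:f([a,A])=0\}.$$
This is a subalgebra, and its unit group is the stabilizer of $f$ in $A^\times$.

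We use the orbit method in the following form ([Kz], [BD]). Let $J$ be a finite-dimensional $k$-algebra with $J^p=0$, and fix a nontrivial additive character $\psi$ of $k$. The irreducible characters of $1+J$ correspond bijectively to the coadjoint orbits $\Omega\subseteq J^*$, by
$$\chi_\Omega(\exp y)=|\Omega|^{-1/2}\sum_{\phi\in\Omega}\psi(\phi(y)).$$
This formula shows that the correspondence respects algebra automorphisms. It also shows that, for an ideal $I$, the constituents of $\chi_\Omega$ on $1+I$ correspond to the orbits in $\Omega|_I$.

The next proposition is a finite version of Duflo's reduction to reductive groups [D]. A similar induction on the character side appears in [Ha].

**Proposition 3.** *Let $A$ be a unital subalgebra of $M_m(k)$, with $p>\max(3,m)$. There is a finite family of semisimple $k$-algebras $L_\sigma$ and integers $w_\sigma$, together with bijections*
$$\operatorname{Irr}(A^\times)\leftrightarrow\bigsqcup_\sigma\operatorname{Irr}(L_\sigma^\times),\qquad A^*/A^\times\leftrightarrow\bigsqcup_\sigma L_\sigma^*/L_\sigma^\times,$$
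*with the following properties. If $\chi\leftrightarrow(\sigma,\rho)$, then $\operatorname{cod}\chi=q^{w_\sigma}\operatorname{cod}\rho$. If $f\leftrightarrow(\sigma,g)$, then*
$$A_f/\mathrm{rad}\cong(L_\sigma)_g/\mathrm{rad},\qquad \dim A+\dim A_f=2w_\sigma+\dim L_\sigma+\dim(L_\sigma)_g.\tag{1}$$

*Proof.* We prove a relative statement by induction on $\dim A$. Fix a nilpotent ideal $I$ and an $A^\times$-stable $(1+I)$-orbit $\Omega_0\subseteq I^*$. Consider only the characters lying over $\chi_{\Omega_0}$ and the forms with $f|_I\in\Omega_0$. The proposition is the case $I=0$.

Let $J=\operatorname{rad}A$. Both sets split according to the $A^\times$-classes of $(1+J)$-orbits $\Omega\subseteq J^*$ with $\Omega|_I=\Omega_0$. Fix one such $\Omega$ and a form $\phi\in\Omega$. Put
$$A_\phi=\{a\in A:\phi([a,J])=0\},\qquad J_\phi=A_\phi\cap J,\qquad B=A_\phi+J.$$
The stabilizers of $\phi$ and $\Omega$ in $A^\times$ are $A_\phi^\times$ and $B^\times$. By Clifford's correspondence, induction is a codegree-preserving bijection from $\operatorname{Irr}(B^\times\mid\chi_\Omega)$ to $\operatorname{Irr}(A^\times\mid\chi_\Omega)$.

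We now make the same reduction for linear forms. The alternating form $\phi([\,\cdot,\cdot\,])$ on $J$ has radical $J_\phi$. So $\phi([a,J_\phi])=0$ holds exactly when $\phi([a,\cdot\,])$ agrees on $J$ with $\phi([y,\cdot\,])$ for some $y\in J$, that is, when $a\in B$. Hence the map
$$J_\phi\to(A/B)^*,\qquad y\mapsto\phi([y,\cdot\,])\tag{2}$$
is surjective. If $f|_J=\phi$ and $y\in J_\phi$, then
$$f\big((1+y)a(1+y)^{-1}\big)=f(a)+\phi([y,a(1+y)^{-1}])=f(a)+\phi([y,a]).$$
So, on forms extending $\phi$, the fibres of $f\mapsto f'=f|_B$ are the $(1+J_\phi)$-orbits. Restriction therefore identifies the $A^\times$-orbits in $A^*$ lying over $\phi$ with the $B^\times$-orbits in $B^*$ lying over $\phi$.

The map $B_{f'}\to(A/B)^*$, $b\mapsto f([b,\cdot\,])$, has kernel $A_f$. By (2), it is already surjective on the nilpotent ideal $J_\phi$ of $B_{f'}$. Consequently
$$B_{f'}/\mathrm{rad}\cong A_f/\mathrm{rad},\qquad\dim B+\dim B_{f'}=\dim A+\dim A_f.$$
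If $B\ne A$, we conclude by applying the induction hypothesis to $(B,J,\Omega)$.

Suppose $B=A$. By Wedderburn's principal theorem, $A_\phi=L\oplus J_\phi$ and $A=L\oplus J$ with $L$ semisimple. Put $w=(\dim J+\dim J_\phi)/2$, which is an integer. Forms extending $\phi$ correspond to their restrictions $g\in L^*$. The group $1+J_\phi$ acts trivially on them, and $A_f=L_g\oplus J_\phi$. This gives (1).

Finally, $\chi_\Omega$ extends to $A^\times$. It suffices to check this over each Sylow subgroup of $L^\times$ [I, 11.31]. For primes other than $p$, it follows from coprimality [I, 8.16]. A Sylow $p$-subgroup lies in a product of special linear groups. For $p\ge5$ these groups are perfect with trivial Schur multiplier [St]. The same then holds for their product, so $\chi_\Omega$ extends over it [I, 11.7].

Gallagher's theorem [I, 6.17] now identifies $\operatorname{Irr}(A^\times\mid\chi_\Omega)$ with $\operatorname{Irr}(L^\times)$. Codegrees are multiplied by $|J|/|\Omega|^{1/2}=q^w$. ∎

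From now on take $A=M_n(R)$ and $p>\max(3,n\ell)$. Trace pairings identify $A^*$ with $A$ and $L_\sigma^*$ with $L_\sigma$. Each pair $(\sigma,g)$ then corresponds to an object $M$ of rank $n$, with $A_f=\operatorname{End}(M)$. The algebra $(L_\sigma)_g$ is the centralizer of $g$.

For a partition $\mu$, let $\operatorname{Hook}(\mu)$ be its multiset of hook lengths. Put $\kappa(\mu)=\sum_i(i-1)\mu_i$. Green's theorem ([G]; [M, IV.6]) parametrizes $\operatorname{Irr}(L^\times)$, for semisimple $L$, by two pieces of data:

* the class of a semisimple element $g\in L^\times$, with centralizer $\prod_uM_{m_u}(\mathbb F_{q^{d_u}})$, say;
* a partition $\mu^u$ of each $m_u$.

Put $H=\biguplus_ud_u\cdot\operatorname{Hook}(\mu^u)$, where $d_u$ scales the hook lengths. The corresponding character has codegree
$$q^{(\dim L-\sum d_um_u)/2-\sum d_u\kappa(\mu^u)}\prod_{h\in H}(q^h-1).$$

Thus each $\chi\in\operatorname{Irr}(\mathrm{GL}_n(R))$ is given by data $(\sigma,g,(\mu^u))$. Let $M$ be the object corresponding to $(\sigma,g)$. By (1) and Lemma 1(4),
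$$M=\bigoplus_uM_u^{m_u},\qquad n=\sum_ud_u|\mu^u|n_u,\qquad n_u:=\frac{\operatorname{rk}M_u}{d_u}\in\mathbb Z_{>0}.\tag{3}$$
Moreover $\operatorname{cod}\chi=q^E\prod_{h\in H}(q^h-1)$, where
$$2E=\ell n^2+\langle M,M\rangle-\sum_ud_u\big(m_u^2+m_u+2\kappa(\mu^u)\big).\tag{4}$$

Call $(E,H)$ the *signature* of $\chi$. For fixed $n$ and $\ell$ there are finitely many signatures, independently of $q$. Distinct signatures give distinct functions $T^E\prod_{h\in H}(T^h-1)$, by cyclotomic factorization. So **for large $p$, the degree of a character determines its signature**.

Each signature that occurs has degree $D(q)$ for some $D\in\mathbb Z[T]$. Indeed, by the $q$-hook formula and $\sum d_um_u\le n$, the product $\prod_{h\in H}(T^h-1)$ divides $\prod_{i\le n}(T^i-1)$. The remaining power of $T$ is non-negative because $\chi(1)$ is an integer.

## 5. Rigid multisets of hook lengths

In general $H$ does not determine the partitions $\mu^u$. We now construct partitions that it does determine, given the constraint (3).

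Fix positive integers $\nu_1=1,\nu_2,\dots,\nu_r$ and an integer $e>2\max\nu_i+1$. Let $I=I_1\sqcup\dots\sqcup I_r$ with $|I_i|=e$, and put $K=re$. Fix algebraically independent real numbers $c_a\in(1,2)$ for $a\in I$. Implied constants below are independent of $n$ and $q$.

For large $n$, put $\omega=n/\sum_i\nu_i\sum_{a\in I_i}c_a$. Choose integers $b_a=c_a\omega+O(1)$ such that
$$n=\sum_i\nu_im_i,\qquad\text{where } m_i=\sum_{a\in I_i}b_a-\binom e2 .$$
This is possible because $\nu_1=1$. Algebraic independence gives the following principle.

> **(P)** For large $n$, an integer polynomial with bounded degree and bounded coefficients that vanishes at $(b_a)$ is identically zero. The same then holds for $(m_i)$.

Indeed, there are finitely many such polynomials, and the top homogeneous part of a nonzero one does not vanish at $(c_a)$.

Recall from [M, I.1, Example 1] that the partition whose first-column hook lengths form a set $\mathcal B$ has size $\sum\mathcal B-\binom{|\mathcal B|}2$. Its hook multiset is
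$$\biguplus_{b\in\mathcal B}\{1,\dots,b\}\ \setminus\ \{b-b':b>b'\text{ in }\mathcal B\}.\tag{5}$$
Let $\lambda^i$ be the partition of $m_i$ with $\mathcal B=\{b_a:a\in I_i\}$. Put $H=\biguplus_i\operatorname{Hook}(\lambda^i)$.

**Lemma 4.** *Let $n$ be large. Suppose that positive integers $d_u,n_u$ and nonempty partitions $\mu^u$ satisfy*
$$\biguplus_ud_u\cdot\operatorname{Hook}(\mu^u)=H,\qquad\sum_ud_u|\mu^u|n_u=n.$$
*Then, after relabelling, the indices are $1,\dots,r$, with $d_i=1$ and $n_i=\nu_i$, and $\mu^i$ is $\lambda^i$ or its transpose.*

*Proof.* Regard multisets as multiplicity functions. By (5), $H(h)\le K$ for all $h$, and $H(h)=0$ for $h\ge2\omega$. Also $H(h)=\#\{a:b_a\ge h\}$ for all but $O(1)$ values of $h$.

Call the pairs $(d_u,\mu^u)$ *pieces*, and call a piece *plain* if $d_u=1$. Let $H_1$ be the contribution of the plain pieces to $H$. Fix $\delta\in(0,1/4)$ with $|c_a-c_{a'}|>4\delta$ for all $a\ne a'$.

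*Step 1: plain pieces have bounded Durfee squares.* Each corner of a partition has hook length one, so the plain pieces have at most $K$ corners in total. Thus there are at most $K$ plain pieces, each with at most $K$ distinct row lengths and at most $K$ distinct column lengths.

A Durfee square of side $j$ therefore contains a square of side $\lceil j/K\rceil$ lying in rows of equal length and in columns of equal length. Hook lengths are constant along its antidiagonal, so $j\le K^2$.

Let $\mathcal S$ be the multiset of lengths of the rows and columns that meet these Durfee squares. Apply (5) to the part of each plain piece to the right of its Durfee square, and to the transpose of the part below it. This gives $H_1(h)=\#\{s\in\mathcal S:s\ge h\}$ for all but $O(1)$ values of $h$.

*Step 2: plain pieces consist of $K$ long rows.* A piece contributing a value at least $\delta\omega$ has $d_u|\mu^u|\ge\delta\omega$. So there are at most $C=O(1)$ such non-plain pieces. Choose a prime factor of $d_u$ for each. By inclusion–exclusion, any $\Delta$ consecutive integers include at least $2^{-C}\Delta-2^C$ that are divisible by none of these primes.

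Hence there is $\Delta=O(1)$ such that any $\Delta$ consecutive integers above $\delta\omega$ include an $h$ with
$$\#\{a:b_a\ge h\}=\#\{s\in\mathcal S:s\ge h\}.$$
Apply this just above $\delta\omega$, and just below and just above each $b_a$. It follows that $\mathcal S$ has exactly one element $b_a+O(1)$ for each $a$, and that its other elements are at most $\delta\omega+O(1)$. Call the $K$ corresponding rows or columns *long*.

No piece has both a long row and a long column, since its largest hook would exceed $2\omega$. After transposing pieces, we may assume that only rows are long. Each long row overhangs the next row by more than $2\delta\omega$ cells, so it supplies every hook length up to $2\delta\omega$.

Since $H\le K$, this exhausts all values of $H$ up to $2\delta\omega$. So plain pieces have no other rows, because the last such row would supply another hook of length one. Also $d_u>2\delta\omega$ for every non-plain piece. In particular, the number of pieces and all the $n_u$ are $O(1)$.

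*Step 3: the non-plain pieces.* The plain pieces partition $I$ into blocks. Their first-column hook lengths are $b_a-y_a$, with $y_a=O(1)$. The numbers $c_a$ and the positive differences $c_a-c_{a'}$ are all distinct, and none is twice another. We may therefore use (5) to examine $H-H_1\ge0$ separately near each of the corresponding multiples of $\omega$.

Near $c_a\omega$ we obtain $y_a\ge0$. Near $(c_a-c_{a'})\omega$, with $a,a'\in I_i$, we find that $a$ and $a'$ lie in the same block and that $y_a=y_{a'}$. Write $y_i$ for this common value. Thus blocks are unions of sets $I_i$, and $H-H_1$ consists of:

* the numbers $b_a-v$ with $0\le v<y_a$;
* the numbers $(b_a-y_a)-(b_{a'}-y_{a'})$, where $c_a>c_{a'}$ and $a,a'$ lie in the same block but in different sets $I_i$.

These numbers are distinct, and none is twice another. So the partition in a non-plain piece has one corner and no hook of length two, and must be $(1)$. The listed numbers are therefore the $d_u$ of the non-plain pieces.

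*Step 4: the size equation.* By (P), the equation $\sum d_u|\mu^u|n_u=\sum\nu_im_i$ is an identity in the variables $b_a$.

Suppose a block contains two of the sets $I_i$. Take $a$ in that block with $c_a$ maximal. The coefficient of $b_a$ on the left is then greater than $e$, while on the right it is some $\nu_i<e$. So the blocks are exactly the sets $I_i$.

Let $n_i$ belong to the $i$th plain piece, and let $n_{a,v}$ belong to the piece with $d_u=b_a-v$. Comparing coefficients of $b_a$, for $a\in I_i$, gives
$$z_i:=\nu_i-n_i=\sum_{0\le v<y_i}n_{a,v}\ \ge\ y_i .$$
Comparing constant terms gives
$$\binom e2\sum_iz_i=\sum_i\sum_{a\in I_i}\Big(n_iy_i+\sum_vv\,n_{a,v}\Big)\le e\sum_i\nu_iy_i\le e\sum_i\nu_iz_i .$$
Since $\binom e2>e\nu_i$ for all $i$, every $z_i$ and every $y_i$ vanishes. ∎

## 6. Proofs of Theorem A and Corollary B

**Proposition 5.** *Let $\tau=(\nu_i,h_{ij})$ be a good profile with $r$ members. For every sufficiently large $n$ there is $D\in\mathbb Z[T]$ such that, for large $p$,*
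$$\operatorname{irr}(\mathrm{GL}_n(R),D(q))=(q-1)^rq^{1-r}N_\tau(q).$$

*Proof.* Take $m_i$, $\lambda^i$ and $H$ from Section 5, and define $E$ by
$$2E=\ell n^2+\sum_{i,j}h_{ij}m_im_j-\sum_i\big(m_i^2+m_i+2\kappa(\lambda^i)\big).$$
By Section 4, it suffices to count the characters with signature $(E,H)$. If this signature never occurs, we take $D=0$.

Let $\mathcal M$ be the set of objects $\bigoplus M_i^{m_i}$, where $(M_i)$ is a tuple of absolutely indecomposable objects with profile $\tau$. The $m_i$ are distinct, so the sum determines the tuple. On each $M_i$, the endomorphism $x$ has a single eigenvalue, which lies in $k$. Since $h_{ij}>0$, these eigenvalues agree. Translation and (G1) therefore give
$$|\mathcal M|=qN_\tau(q).$$

Let $\Sigma$ be the set of indices $\sigma$ with
$$L_\sigma\cong\prod_iM_{m_i}(k),\qquad 2w_\sigma+2\sum_im_i^2=\ell n^2+\sum_{i,j}h_{ij}m_im_j .$$

**Claim.** *The object corresponding to $(\sigma,g)$ lies in $\mathcal M$ exactly when $\sigma\in\Sigma$ and $g$ is central.*

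Suppose that $\sigma\in\Sigma$ and $g$ is central. By (1), the object is $\bigoplus M_i^{m_i}$ with each $M_i$ absolutely indecomposable, and
$$\sum_im_i\operatorname{rk}M_i=\sum_im_i\nu_i,\qquad\sum_{i,j}\langle M_i,M_j\rangle m_im_j=\sum_{i,j}h_{ij}m_im_j .$$
The first equation bounds the ranks, and hence the Hom dimensions. By (P) and the symmetry in Lemma 1(1), the profile is $\tau$.

Conversely, suppose the object lies in $\mathcal M$. Then $(L_\sigma)_g/\mathrm{rad}\cong\prod M_{m_i}(k)$. So all simple factors of $L_\sigma$ are matrix algebras over $k$, the eigenvalues of $g$ lie in $k$, and $g$ has exactly $r$ kinds of Jordan block. Say the $i$th kind lies in the factor $z(i)$, has size $s_i$, and occurs $m_i$ times.

The factor $z$ has size $m'_z=\sum_{z(i)=z}s_im_i$. Also $\dim(L_\sigma)_g=\sum\gamma_{ij}m_im_j$. Here $\gamma_{ij}=\min(s_i,s_j)$ if the two kinds have the same factor and eigenvalue, and $\gamma_{ij}=0$ otherwise.

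Compare with the object $M'=\bigoplus_z(M'_z)^{m'_z}$ corresponding to $(\sigma,0)$. Its rank is $n$, so the numbers $s_i\operatorname{rk}M'_{z(i)}$ are bounded. By (P), they equal $\nu_i$. Subtracting the two instances of (1) and applying (P) gives
$$h_{ij}-\gamma_{ij}=s_is_j\big(\langle M'_{z(i)},M'_{z(j)}\rangle-\delta_{z(i),z(j)}\big).\tag{6}$$

For $i=j$, Lemma 1(2) yields $h_{ii}\ge s_i(\ell\nu_i-s_i+1)$. Since $s_i$ divides $\nu_i$, condition (G2) forces $s_i=1$.

Suppose $z(i)=z(j)$ with $i\ne j$. The two eigenvalues then differ, so $\gamma_{ij}=0$. We obtain $\nu_i=\nu_j$, and (6) gives $h_{ii}=h_{jj}=h_{ij}+1$. This contradicts (G3).

So each factor contains a single kind of block, of size one. Thus $g$ is central, and $\sigma\in\Sigma$ by (1). This proves the claim, and hence $|\mathcal M|=q^r|\Sigma|$.

Now let $\chi$ have signature $(E,H)$. By (3) and Lemma 4, its object is $\bigoplus M_i^{m_i}$, with $M_i$ absolutely indecomposable of rank $\nu_i$. Its partition $\mu^i$ is $\lambda^i$ or the transpose. Equation (4) becomes
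$$\sum_{i,j}\big(\langle M_i,M_j\rangle-h_{ij}\big)m_im_j=2\sum_i\big(\kappa(\mu^i)-\kappa(\lambda^i)\big).$$

The number $\kappa(\lambda^i)$ is a polynomial of degree one in the $b_a$. For the transpose, $2\kappa$ equals $\sum_{a\in I_i}b_a^2$ plus terms of lower degree. Apply (P). The mixed terms $b_ab_{a'}$ give $\langle M_i,M_j\rangle=h_{ij}$ for all $i,j$. The square terms then give $\mu^i=\lambda^i$.

By the claim, $\chi$ has data $(\sigma,g,(\lambda^i))$ with $\sigma\in\Sigma$ and $g$ central and invertible. Conversely, all such data have signature $(E,H)$. Their number is
$$(q-1)^r|\Sigma|=(q-1)^rq^{1-r}N_\tau(q).\qquad∎$$

**Proof of Theorem A.** For $\mathbb F_q[t]/(t^\ell)$, combine Propositions 2 and 5. Only finitely many profiles are needed, so every sufficiently large $n$ serves for all of them. Hadas's theorem, stated in Section 1, transfers the identity to $W_\ell(\mathbb F_q)$. ∎

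**Proof of Corollary B.** Let $X$ be the affine curve $y^2=x^3-x$, and write $|X(\mathbb F_p)|=p-a_p$. Classically, $|a_p|\le2\sqrt p$, and $p-(a_p/2)^2$ is the square of an integer when $p\equiv1\pmod4$.

Suppose $a_p$ were finitely uniform. Each rational function used infinitely often would have degree at most zero, so $a_p$ would be bounded. There would then be only $O(\sqrt Y)$ primes $p\equiv1\pmod 4$ below $Y$. This contradicts Dirichlet's theorem on their density.

So $|X(\mathbb F_p)|$ is not finitely uniform. By Theorem A, neither is at least one of the character counts. ∎

## 7. Proof of Theorem C

Fix $\nu=(\nu_1,\dots,\nu_r)$. Let $Q$ have $a_{ij}$ arrows from $i$ to $j$ for each $i\le j$. Put
$$Z_{Q,\nu}(q)=\sum_V\frac{\#\{\text{nilpotent endomorphisms of }V\}}{|\operatorname{Aut}V|},$$
where $V$ runs over the isomorphism classes of locally free representations over $R$ of rank $\nu$. We evaluate this sum in two ways, as in the Kac–Stanley–Hua computation over a field.

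First, $Z_{Q,\nu}$ is the number of pairs consisting of a representation on $(R^{\nu_i})_i$ and a nilpotent endomorphism, divided by $\prod_i|\mathrm{GL}_{\nu_i}(R)|$. Choose the endomorphism first. It makes each $R^{\nu_i}$ a nilpotent object $M_i$, and the arrows are then arbitrary homomorphisms $M_i\to M_j$. Grouping by profile gives
$$Z_{Q,\nu}(q)=\sum_{\tau}q^{\sum_{i\le j}a_{ij}h_{ij}}\,U_\tau(q),\qquad U_\tau(q)=\sum_{(M_i)}\prod_i\frac1{|\operatorname{Aut}M_i|}.\tag{7}$$
Here $\tau$ runs over the profiles with ranks $\nu$, and the second sum runs over nilpotent tuples of profile $\tau$.

Let each $a_{ij}$ and each $h_{ij}$ range over $\{0,\dots,\ell\nu_i\nu_j\}$. The coefficient matrix in (7) is then a tensor product of invertible Vandermonde matrices. So every $U_\tau$ is a $\mathbb Q(q)$-linear combination of the $Z_{Q,\nu}$. For good $\tau$, condition (G1) gives $|\operatorname{Aut}M_i|=(q-1)q^{h_{ii}-1}$, so $N_\tau$ is also such a combination. By Proposition 2, the functions $Z_{Q,\nu}$ span all point counts.

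Second, an endomorphism is nilpotent, or invertible, exactly when it is so modulo the radical. There are $q^{m^2-m}$ nilpotent $m\times m$ matrices over $\mathbb F_q$ (Fine–Herstein). Krull–Schmidt decomposition therefore gives
$$\sum_\nu Z_{Q,\nu}(q)\,\mathbf y^\nu=\prod_{\rho\ne0}\prod_{d\ge1}\Bigg(\sum_{m\ge0}\frac{q^{d(m^2-m)}}{|\mathrm{GL}_m(\mathbb F_{q^d})|}\,\mathbf y^{md\rho}\Bigg)^{\iota(\rho,d)} .$$
Here $\iota(\rho,d)$ counts the indecomposables of rank $d\rho$ whose endomorphism ring has residue field $\mathbb F_{q^d}$. By Galois descent (see [V, §2.1]), these correspond to Frobenius orbits of size $d$ of absolutely indecomposable representations of rank $\rho$. With $\mu$ the Möbius function,
$$\iota(\rho,d)=\frac1d\sum_{j\mid d}\mu(d/j)\,A_{Q,\rho,\ell}(q^j).$$
So each $Z_{Q,\nu}(q)$ is a polynomial over $\mathbb Q(q)$ in finitely many of the values $A_{Q,\rho,\ell}(q^j)$.

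Suppose every $A_{Q,\rho,\ell}$ were finitely uniform outside finitely many characteristics. Then every $Z_{Q,\nu}$, and hence every point count, would be finitely uniform on the primes. The curve $y^2=x^3-x$ shows that this is false. ∎
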